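\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\ZZ}{{\bf Z}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\PP}{{\bf P}}
\newcommand{\Af}{{\bf A}}
\newcommand{\bS}{{\mathbb S}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\Sing}{\operatorname{Sing}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}

\title{Spinor Varieties and Hartshorne's Local Conjecture\\ in Positive Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

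\begin{abstract}
Hartshorne conjectured that a smooth subvariety of $\PP^N$ of dimension greater than $2N/3$ is a complete intersection, and he proposed a local version for isolated singularities. We show that the local version, taken with the same bound as the projective one, is false in every positive characteristic and in mixed characteristic. The counterexample has dimension ten and codimension four. It comes from the spinor tenfold and an inseparable map to a quadric. The construction also gives ninefolds in $\PP^{13}$ that are not even set-theoretic complete intersections: a locally factorial local complete intersection in every positive characteristic, and a regular variety over an imperfect field of characteristic two. Finally, we prove that the odd-dimensional quadrics in characteristic two are the only smooth non-linear projective varieties whose tangent spaces have a common point.
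\end{abstract}

\section{Introduction}

In \cite{vGM} van Geemen and Marrani proved that in characteristic two the principal minors of symmetric matrices parametrize a spinor variety. They traced this back to the exceptional isogeny between orthogonal and symplectic groups. That isogeny exists because all tangent spaces of an odd-dimensional quadric pass through one point, its nucleus. For $4\times4$ matrices their variety is the spinor tenfold, which is cut out by ten quadrics and lies on a smooth one:
\[
\bS\subset Q^{14}\subset\PP^{15}.
\]

This tenfold also marks the boundary of Hartshorne's conjecture \cite{H}, according to which a smooth subvariety of $\PP^N$ of dimension greater than $2N/3$, over an algebraically closed field, is a complete intersection. The same paper contains a local version \cite[Conjecture~5.1]{H}. Let $A$ be a regular local ring of dimension $n$, and let $P$ be a prime ideal such that $A/P$ is an isolated singularity of dimension~$d$. For a cone, the hypothesis of the projective conjecture reads
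\begin{equation}\label{bound}
d>\tfrac13(2n+1).
\end{equation}
By the local conjecture we mean the assertion that \eqref{bound} forces $P$ to be generated by $n-d$ elements.

In \cite{H} the inequality is printed with $2n-1$ in place of $2n+1$. De Jong \cite{dJ} observed that Tango's bundle contradicts the printed version, with $(n,d)=(6,4)$, and that \eqref{bound} is the inequality matching the projective conjecture. The cones over ${\rm Gr}(2,5)$ and over $\bS$ are not complete intersections and have $d=\frac13(2n+1)$. We know of no earlier example beyond this boundary. There are positive results under additional bounds on the number of equations \cite{Fa} or on the degree \cite{H,ESS,deg}.

We will show that the local conjecture fails with
\[
(n,d)=(14,10),
\]
both in characteristic $p$ and in mixed characteristic $(0,p)$, for every prime $p$ (Theorem~\ref{thm}).

The starting point is that $\bS$ has codimension five in $\PP^{15}$ but only four in $Q^{14}$. In characteristic $p$ the identity
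\[
x_1^py_1^p+\dots+x_7^py_7^p-t\cdot t^{p-1}=0,\qquad t:=x_1y_1+\dots+x_7y_7,
\]
defines a finite map
\[
\psi\colon\ \Af^{14}\longrightarrow\{\text{cone over }Q^{14}\}.
\]
For $p=2$ this is the map given by the exceptional isogeny. The differential of $\psi$ has rank at most one, so the preimage of the cone over $\bS$ is very singular. We remove all its singularities outside the origin by composing $\psi$ with an orthogonal transformation that varies from point to point.

In Section~\ref{proj} we carry out the construction with homogeneous polynomials. We obtain ninefolds in $\PP^{13}$, thus in the range of the projective conjecture, which are not set-theoretic complete intersections. One is regular, over an imperfect field of characteristic two (Theorem~\ref{regular}). The others exist over every algebraically closed field of positive characteristic; they are local complete intersections and are smooth in codimension three (Theorem~\ref{factorial}). None of these ninefolds is smooth. We therefore do not settle the projective conjecture as stated above, nor the local conjecture for rings containing~$\QQ$.

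Several ingredients are known. The analogue of $\psi$ on $\PP^5$ in characteristic two underlies Tango's bundle \cite{T}. Frobenius powers are used in a similar way to construct bundles of low rank on $\PP^4$ and $\PP^5$ in \cite{Ku,KPR}. The use of general translates goes back to Kleiman \cite{Kl}, and the argument with minors in Proposition~\ref{prop} is in the spirit of \cite{Fa}.

Since the nucleus of a quadric is behind both \cite{vGM} and our construction, we ask in Section~\ref{strange} which other smooth varieties have a point common to all their tangent spaces. The answer was known for curves, hypersurfaces \cite{KP} and complete intersections \cite{Fu}. We prove in general that only linear spaces do (Theorem~\ref{thmstrange}). This gives the form that Wahl's characterization of projective space \cite{W} takes, for very ample line bundles, in any characteristic.

\section{The maps}

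\subsection{The fields}
Unless stated otherwise, $K$ is an algebraically closed field of characteristic $p>0$, and $r>1$ is a power of~$p$. The schemes in Sections~\ref{spinor} and~\ref{quadric} are defined over $\ZZ$, and we use the same letters for their base changes. The punctured spectrum of a local ring is the complement of its closed point. The ring is an isolated singularity if its punctured spectrum is regular.

\subsection{The spinor tenfold}\label{spinor}
We recall some standard facts, valid in every characteristic; see \cite{C}, \cite[Section~1]{Mu} and \cite[Section~4]{vGM}. An alternating $5\times5$ matrix $Y=(y_{ij})$ defines a maximal isotropic subspace
\[
W_Y:=\operatorname{im}\begin{pmatrix}{\bf I}\\ Y\end{pmatrix}
\]
for the quadratic form $\xi_1\xi_6+\dots+\xi_5\xi_{10}$. The family $\bS$ of maximal isotropic subspaces containing the $W_Y$ is smooth and projective over $\ZZ$, with geometrically connected fibers of dimension ten. We write $\cU$ for its tautological bundle, of rank five.

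We use the coordinates of \cite{vGM}. For $I\subset\{1,2,3,4\}$, let $\tilde I$ be the one of the sets $I$, $I\cup\{5\}$ which has even cardinality. Let $z_I$ be the Pfaffian of the principal submatrix of $Y$ indexed by $\tilde I$. The sixteen $z_I$ extend to an embedding $\bS\subset\PP^{15}$, in which the $W_Y$ form the chart $z_\varnothing\ne0$. One has
\begin{equation}\label{bundles}
\omega_\bS\cong\cO(-8),\qquad \det\cU^*\cong\cO(2).
\end{equation}
Under the second isomorphism, the determinant of the projection of $\cU$ to the first five coordinates is $z_\varnothing^2$.

As a scheme, $\bS$ is defined by ten quadrics:
\begin{gather*}
q_i=\sum\pm z_Iz_J,\qquad q_{i+5}=\sum\pm z_{I\cup\{i\}}z_{J\cup\{i\}}\qquad(1\le i\le4),\\
q_5=\sum_{\sharp I\ \rm even}\pm z_Iz_{I^c},\qquad q_{10}=\sum_{\sharp I\ \rm odd}\pm z_Iz_{I^c}.
\end{gather*}
The sums in the first line run over the unordered pairs $\{I,J\}$ of complementary subsets of $\{1,2,3,4\}\setminus\{i\}$. Those in the second line run over unordered pairs $\{I,I^c\}$ of complementary subsets of $\{1,2,3,4\}$. Each quadric has four terms, and the signs will not matter.

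\subsection{A quadric containing the spinor tenfold}\label{quadric}
Every coordinate occurs exactly once in $q:=q_5+q_{10}$. For $I\subset\{1,2,3\}$ put $u_I:=z_I$ and $v_I:=\pm z_{I^c}$, with signs chosen so that
\[
q=\sum_{I\subset\{1,2,3\}}u_Iv_I .
\]
Thus $q=0$ is a smooth quadric $Q^{14}$ containing $\bS$. Let
\[
C\subset D\subset\Af^{16}\setminus\{0\}
\]
be the punctured cones over $\bS$ and $Q^{14}$. They are smooth over $\ZZ$, of relative dimensions $11$ and $15$. In particular $C$ is locally defined by four equations in~$D$. Let $G={\rm SO}(q)$, a smooth group scheme over $\ZZ$ with connected fibers.

\begin{Lemma}\label{translate}
For any morphism $z\colon T\to D$, the scheme
\[
\Sigma:=\{(x,g)\in T\times G\colon g\,z(x)\in C\}
\]
is smooth over $T$ and has codimension four in $T\times G$.
\end{Lemma}

\begin{proof}
Let $e$ be the bilinear form associated with $q$. The Lie algebra of $G$ contains the maps
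\[
w\longmapsto e(w,a)b-e(w,b)a .
\]
Given a geometric point $w$ of $D$, choose $a$ with $e(w,a)=1$. For $b\in w^\perp=T_wD$ this map sends $w$ to~$b$. Thus the orbit maps $G\to D$ have surjective differential, and $G\times D\to D\times D$, $(g,w)\mapsto(gw,w)$, is smooth. By base change, so is the map $T\times G\to T\times D$, $(x,g)\mapsto(x,g\,z(x))$. The scheme $\Sigma$ is the preimage of $T\times C$.
\end{proof}

\subsection{A map from affine space to the quadric}\label{psi}
Let $x_I$, $y_I$ be coordinates on $\Af^{14}_K$, indexed by the seven non-empty subsets $I$ of $\{1,2,3\}$. Put $t:=\sum x_Iy_I$ and define $\psi\colon\Af^{14}\to\Af^{16}$ by
\begin{equation}\label{defpsi}
u_\varnothing=t,\qquad v_\varnothing=-t^{r-1},\qquad u_I=x_I^r,\qquad v_I=y_I^r\qquad(I\ne\varnothing).
\end{equation}
Then $q\circ\psi=-t^r+\sum(x_Iy_I)^r=0$, and $\psi$ vanishes only at the origin. Hence it restricts to a map
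\[
\psi\colon\ \Af^{14}\setminus\{0\}\longrightarrow D .
\]

\begin{Example}[the case $r=2$]\label{r2}
All coordinates of $\psi$ are now quadratic forms, and $u_\varnothing=v_\varnothing$. We get a morphism from $\PP^{13}$ to the smooth quadric
\[
Q^{13}\colon\quad u_\varnothing^2=\sum_{I\neq\varnothing}u_Iv_I .
\]
The projection of $Q^{13}$ from its nucleus forgets $u_\varnothing$, and its composition with $\psi$ is the Frobenius map. These two morphisms are the analogues, for points instead of maximal isotropic subspaces, of the maps $\alpha$ and $\beta$ of \cite{vGM}.
\end{Example}

Our main result, which is proved in Section~\ref{secthm}, is the following.

\begin{Theorem}\label{thm}
Let $K$ be an algebraically closed field of characteristic $p>0$, and let $A$ be the ring of formal power series in $14$ variables over $K$. Then $A$ has a prime ideal $P$ of height four such that $A/P$ is an isolated singularity and $P$ cannot be generated by four elements.

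For every prime $p$, such an ideal also exists in some regular local ring of dimension $14$ with characteristic zero and residue characteristic $p$.
\end{Theorem}

Since $\dim A/P=10>\frac{29}3$, these ideals satisfy \eqref{bound}.

\section{The proof of Theorem \ref{thm}}\label{secthm}

\subsection{Pull-backs of the spinor cone}
We use two classical bounds on heights.
\begin{itemize}
\item If $P_1$, $P_2$ are primes in a regular local ring, then $\operatorname{ht}(P_1+P_2)\le\operatorname{ht}P_1+\operatorname{ht}P_2$ (Serre's inequality, \cite[Chapter~V, Theorem~3]{Se}).
\item The maximal minors of an $a\times b$ matrix over a noetherian ring, with $a\ge b$, generate either the unit ideal or an ideal of height at most $a-b+1$ \cite{EN}.
\end{itemize}

\begin{Lemma}\label{height}
Let $(A,\fm)$ be a regular local ring and let $z$ be a vector of sixteen elements of $\fm$. Then the ideal $(q_1(z),\dots,q_{10}(z))$ has height at most five.
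\end{Lemma}

\begin{proof}
Adjoin sixteen variables $Z_I$ to $A$ and localize at the ideal generated by $\fm$ and the $Z_I$. In this regular local ring the ideal of the cone over $\bS$ is a prime of height five, and it contains the $q_k(Z)$. The $Z_I-z_I$ generate a prime of height sixteen, with quotient $A$. By Serre's inequality the sum of these primes has height at most $21$, so its image in $A$ has height at most five.
\end{proof}

\begin{Proposition}\label{prop}
Let $(A,\fm)$ be a regular local ring of dimension $14$, with punctured spectrum~$T$. Let $z\in A^{16}$ satisfy $q(z)=0$, and suppose that its entries generate an $\fm$-primary ideal, so that $z$ defines a morphism $T\to D$. Assume that the scheme $X:=z^{-1}(C)$ is regular and of codimension four at each of its points.

Then $X$ is the punctured spectrum of $A/P$ for a prime ideal $P$ of height four, and $P$ cannot be generated by four elements.
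\end{Proposition}

\begin{proof}
By Lemma~\ref{height}, $X$ is not empty. The ideal $P$ of its closure is an intersection of primes of height four. The sum of two such primes has height at most $8<14$, so two distinct components of $X$ would meet in $T$. This is impossible because $X$ is regular. Hence $P$ is prime and $\dim A/P=10$.

Suppose that $P=(h_1,\dots,h_4)$, and write
\[
q_k(z)=\sum_{j=1}^4c_{kj}h_j,\qquad 1\le k\le10 .
\]
At a point $x\in X$, with residue field $k(x)$, the $h_j$ form a basis of $P\otimes k(x)$, and the $q_k(z)$ span this space. So the $10\times4$ matrix $(c_{kj})$ has rank four at every point of $X$. If its maximal minors generated a proper ideal of $A/P$, that ideal would have height at most $7<10$, and hence a zero on~$X$. Therefore one of the minors is a unit. It follows that $P$ is generated by four of the $q_k(z)$, say those with $k=k_1,\dots,k_4$.

For $x\in X$, the conormal space of $C$ in $D$ at $z(x)$, tensored with $k(x)$, has dimension four and surjects onto $P\otimes k(x)$. Hence it has the basis $q_{k_1},\dots,q_{k_4}$. Thus the five quadrics $q,q_{k_1},\dots,q_{k_4}$ give a basis of the fiber of $N^*(2)$ at the image of $x$ in $\bS$, where $N$ is the normal bundle of $\bS$ in $\PP^{15}$.

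By \eqref{bundles} we have $\det N\cong\cO(8)$. The exterior product of the five quadrics is therefore a section of
\[
\det\big(N^*(2)\big)\cong\cO_\bS(2).
\]
Some positive power of this section is the restriction of a homogeneous polynomial $F$ of positive degree with integer coefficients. The element $F(z)$ lies in $\fm$ and has no zero on $X$. Since $\dim A/P>1$, this contradicts Krull's principal ideal theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm}]
We first work over $K$. Apply Lemma~\ref{translate} to $\psi$. We get a smooth locally closed subscheme
\[
\Sigma=\{(x,g)\colon x\ne0,\ g\,\psi(x)\in C\}\subset\Af^{14}\times G
\]
of codimension four. Embed $\Af^{14}\times G$ in an affine space, and let $\Lambda$ be its intersection with $\dim G$ general affine hyperplanes. A general hyperplane section of a smooth locally closed subvariety of affine space is smooth, in any characteristic \cite[Th\'eor\`eme~6.3]{J}. Hence $\Lambda$ is smooth of dimension~$14$, and $\Sigma\cap\Lambda$ is smooth of codimension four in $\Lambda$. Moreover $\Lambda\cap(\{0\}\times G)$ is finite and non-empty.

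Let $A$ be the completed local ring of $\Lambda$ at a point of this finite set. It is a power series ring in $14$ variables over $K$. The function $(x,g)\mapsto g\,\psi(x)$ gives a vector $z\in A^{16}$ with $q(z)=0$. On $\Lambda$ this function vanishes exactly where $x=0$, so the entries of $z$ generate an $\fm$-primary ideal.

The scheme $z^{-1}(C)$ is the base change of $\Sigma\cap\Lambda$ to $A$. Local rings of varieties are excellent, so $\operatorname{Spec}A\to\Lambda$ is flat with regular fibers. Hence $z^{-1}(C)$ is regular of codimension four, and Proposition~\ref{prop} gives the first statement.

For the second statement, let $t=\sum x_Iy_I$ as before and put
\[
A_0:=\ZZ[x_I,y_I]_{(p,\,x_I,\,y_I)}\big/(p-t).
\]
The element $p-t$ is not in the square of the maximal ideal, and it does not divide $p$. So $A_0$ is a regular local ring of dimension $14$ and of characteristic zero. Write $t^p=\sum x_I^py_I^p+p\delta$, where $\delta$ is a form of degree $2p$ with integer coefficients. Define $z_0\in A_0^{16}$ by
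\[
u_\varnothing=t,\qquad v_\varnothing=\delta-t^{p-1},\qquad u_I=x_I^p,\qquad v_I=y_I^p\qquad (I\neq\varnothing).
\]
Then $q(z_0)=(t-p)\delta=0$, and the entries of $z_0$ generate an ideal primary to the maximal ideal $\fm_0$ of $A_0$.

Let $A$ be the local ring of $\operatorname{Spec}A_0\times G$ at the generic point of the closed fiber. It is flat over $A_0$ and has maximal ideal $\fm_0A$, so it is regular of dimension $14$ and has the required characteristics. Let $g\in G(A)$ be the tautological element and put $z:=gz_0$. By Lemma~\ref{translate}, $z^{-1}(C)$ has codimension four and is a localization of a scheme that is smooth over the punctured spectrum of $A_0$. Hence it is regular, and Proposition~\ref{prop} applies again.
\end{proof}

\section{From local rings to projective varieties}\label{proj}

\subsection{Global aspects}\label{global}
The quadrics $q_k$ are homogeneous for each of the gradings
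\begin{equation}\label{weights}
\deg z_I=d_0+\sum_{i\in I}a_i,\qquad d_0>0,\quad a_1,\dots,a_4\ge0 .
\end{equation}
Suppose we are given forms $z_I$ on $\PP^{13}$ of these degrees, without common zeros, such that $q(z)=0$. The $q_k(z)$ then define a subscheme
\[
Z\subset\PP^{13},
\]
whose punctured cone is $z^{-1}(C)$. It is locally defined by four equations, and it is non-empty by Lemma~\ref{height}. So all its components have dimension at least nine. Any two of them meet, since $9+9\geq13$.

\begin{Proposition}\label{notstci}
The underlying set of $Z$ is not the zero set of four forms.
\end{Proposition}

\begin{proof}
We may assume that the field is algebraically closed. Put $a_5:=0$. Multiplying each $z_I$ by $\lambda^{\deg z_I}$ multiplies $y_{ij}$ by $\lambda^{a_i+a_j}$. On the chart $z_\varnothing\neq0$, and hence on all of $\bS$, this is the action of the diagonal matrix with entries $\lambda^{-a_1},\dots,\lambda^{-a_5},\lambda^{a_1},\dots,\lambda^{a_5}$. So the pull-back of $\cU$ to $z^{-1}(C)$ descends to a maximal isotropic subbundle $\cU_Z$ on $Z$, with an exact sequence
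\begin{equation}\label{seq}
0\longrightarrow\cU_Z\longrightarrow\bigoplus_{i=1}^5\big(\cO_Z(-a_i)\oplus\cO_Z(a_i)\big)\longrightarrow\cU_Z^*\longrightarrow0 .
\end{equation}
Let $h$ be the hyperplane class in the $\ell$-adic cohomology of $Z$, with $\ell\neq p$. The determinant of the projection to the first five coordinates, divided by $z_\varnothing^2$, is regular and nowhere zero on $C$. It therefore gives an isomorphism $\det\cU_Z^*\otimes\cO_Z(-\sum a_i)\cong\cO_Z(2d_0)$, and
\begin{equation}\label{c1}
c_1(\cU_Z^*)=(2d_0+a_1+\dots+a_4)\,h .
\end{equation}
The linear form $\xi_5+\xi_{10}$ is the pairing with a non-isotropic vector. A maximal isotropic subspace is its own orthogonal, so this form is non-zero on each of them. It gives a nowhere vanishing section of $\cU_Z^*$, and thus $c_5(\cU_Z^*)=0$.

Now suppose that $Z$ is the zero set of four forms. Its complement is smooth of dimension $13$ and is a union of four affine open sets. By Artin's vanishing theorem it has no cohomology in degrees above $16$. By Poincar\'e duality it has no compactly supported cohomology in degrees below $10$ \cite[Chapter~VI]{Mi}. Hence $H^i(\PP^{13},\QQ_\ell)\to H^i(Z,\QQ_\ell)$ is bijective for $i\le8$.

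It follows that $c(\cU_Z^*)=R(h)$ for a polynomial $R\in\QQ_\ell[T]$ of degree at most four. Since $\dim Z\geq9$, the classes $1,h,\dots,h^8$ are non-zero, and \eqref{seq} gives
\[
R(T)R(-T)=\prod_{i=1}^4\big(1-a_i^2T^2\big).
\]
Thus $R(T)=\prod(1\pm a_iT)$ for some choice of signs. The coefficient of $T$ is then an integer not exceeding $a_1+\dots+a_4$, which contradicts \eqref{c1}.
\end{proof}

\subsection{A regular ninefold}

\begin{Theorem}\label{regular}
Let $K$ have characteristic two and let $L$ be the function field of $G_K$. There is a regular integral subscheme $Z\subset\PP_L^{13}$ of dimension nine which is not a set-theoretic complete intersection.
\end{Theorem}

\begin{proof}
Take $r=2$, so that $\psi$ is given by quadratic forms. Let $g\in G(L)$ be the generic point and put $z:=g\psi$. This has the degrees \eqref{weights} with $d_0=2$ and all $a_i=0$. The punctured cone over $Z$ is the generic fiber of $\Sigma\to G$, where $\Sigma$ is the smooth $K$-scheme obtained by applying Lemma~\ref{translate} to~$\psi$. Hence $Z$ is regular of codimension four. It is integral because any two components meet. Now apply Proposition~\ref{notstci}.
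\end{proof}

\subsection{A locally factorial ninefold}
Over $K$ itself we let the orthogonal transformation depend on the point, as far as the degrees allow. We need the following standard form of Bertini's theorem.

\begin{Lemma}\label{bertini}
Let $X\subset\PP^{13}$ be reduced and locally closed. Let $s$ be a section of a vector bundle $\cE$ of rank $c$ on $X$, and let $\lambda\colon\bigoplus\cO_X(d_j)\to\cE$ be surjective, with all $d_j>0$. For general forms $b_j$ of degree $d_j$, the zero scheme of $s+\lambda(b)$ has dimension at most $\dim X-c$. It is smooth of codimension $c$ at those of its points where $X$ is smooth.
\end{Lemma}

\begin{proof}
The value and the first derivatives of a form of positive degree at a given point are arbitrary, hence so are those of $s+\lambda(b)$. Vanishing at that point imposes $c$ conditions on $b$. If $X$ is smooth of dimension $m$ there, vanishing with a non-surjective differential imposes at least $m+1$ conditions. Both claims follow by counting dimensions.
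\end{proof}

We also need the shape of $C$ in the coordinates $u$, $v$. Write $J'$ for the complement of $J$ in $\{1,2,3\}$. Then
\[
q_4=\sum_{\sharp J\le1}\pm u_Ju_{J'},\qquad q_9=\sum_{\sharp J\le1}\pm v_Jv_{J'},
\]
and the other eight quadrics are bilinear in $u$ and $v$. The subgroup ${\rm Spin}(8)\subset{\rm Spin}(10)$ fixing the fourth hyperbolic plane acts on $u$ and $v$ by its two half-spin representations. It is transitive on the seven-dimensional variety
\[
B:=\{u\ne0\colon q_4(u)=0\}.
\]
So the eight linear equations for $v$ have constant rank on $B$. Since $\dim C=11$, the part $u\ne0$ of $C$ is a vector bundle $\cF$ of rank four on $B$. It is a subbundle of the rank seven bundle $u^\perp:=\{v\colon\sum u_Iv_I=0\}$.

\begin{Theorem}\label{factorial}
Over every algebraically closed field of positive characteristic there is a variety $Z\subset\PP^{13}$ of dimension nine with the following properties.
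\begin{enumerate}
\item[$(1)$] $Z$ is a local complete intersection and $\dim\Sing Z\le5$. In particular, $Z$ is normal and locally factorial.
\item[$(2)$] $Z$ is not a set-theoretic complete intersection.
\end{enumerate}
\end{Theorem}

\begin{proof}
Take $r\ge3$ and put $a:=r(r-2)$. We use the degrees \eqref{weights} with $d_0=7r$ and $(a_1,\dots,a_4)=(a,a,a,4a)$. Thus
\[
\deg u_I=7r+a\,\sharp I,\qquad \deg v_I=7r^2-\deg u_I\qquad(I\subset\{1,2,3\}).
\]
We write $V(\,\cdot\,)$ for zero sets in $\PP^{13}$.

\emph{Step 1.} For $I\ne\varnothing$ choose general forms $f_I$, $g_I$ with
\[
\deg f_I=7+(r-2)\,\sharp I,\qquad\deg g_I=7r-\deg f_I .
\]
Substitute them for $x_I$, $y_I$ in \eqref{defpsi}. This gives $t=\sum f_Ig_I$ and forms $u_I$, $v_I$ of the required degrees.

The fourteen forms $f_I$, $g_I$ have no common zero. So they define a finite surjection $\Af^{14}\to\Af^{14}$, and taking preimages under it preserves dimensions. The hypersurface $t=0$ is smooth: apply Lemma~\ref{bertini} to the $g_I$ outside $V(f)$ and to the $f_I$ outside $V(g)$.

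The set $V(u)=V(f)$ has dimension six. On it $v_\varnothing=0$, and $q_9(v)$ is the $r$-th power of $\sum_{\sharp J=1}\pm g_Jg_{J'}$. Hence $V(u,q_9(v))$ has dimension five.

\emph{Step 2.} For $\sharp J\le1$ choose general forms $b_J$ of degree $a(3-2\,\sharp J)>0$, and put
\[
u'_J:=u_J,\qquad u'_{J'}:=u_{J'}+b_Ju_J,\qquad v'_J:=v_J-b_Jv_{J'},\qquad v'_{J'}:=v_{J'} .
\]
This invertible transformation preserves $q$, and $V(u')=V(u)$. By semicontinuity, starting from $b=0$, we have
\begin{equation}\label{five}
\dim V(u,q_9(v'))\le5 .
\end{equation}
Let $H$ be the hypersurface defined by
\[
q_4(u')=q_4(u)+\sum_{\sharp J\le1}\pm b_Ju_J^2 .
\]
By Lemma~\ref{bertini}, $H$ is smooth outside $V(t,f_1,f_2,f_3)$. At a point of this set the differential of $q_4(u')$ is $\pm f_{123}^r\,dt$, because the $u_I$ with $I\neq\varnothing$ are $r$-th powers. As $t=0$ is smooth,
\[
\Sing H=V(t,f_1,f_2,f_3,f_{123}).
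\]
This set has dimension eight. In particular $H$ is reduced.

\emph{Step 3.} Choose an alternating $8\times8$ matrix $M$ whose entries $m_{IJ}$ above the diagonal are general forms of degree
\[
\deg v_I-\deg u_J=a(7-\sharp I-\sharp J)>0 .
\]
Put $v'':=v'+Mu'$. The forms $(u',v'')$ have no common zero and satisfy $q=0$. Let $Z$ be the subscheme that they define as in Section~\ref{global}.

On $H^\circ:=H\setminus V(u)$, the bundle $u^\perp/\cF$ gives, by means of $u'$, a vector bundle $\cE$ of rank three. The scheme $Z\setminus V(u)$ is the zero scheme of the section of $\cE$ induced by $v''$. For a non-zero vector~$w$, the map $M\mapsto Mw$ from alternating matrices to $w^\perp$ is surjective. So Lemma~\ref{bertini} applies to the $m_{IJ}$, both on $H^\circ$ and on $H^\circ\cap\Sing H$.

It shows that $Z$ is smooth of dimension nine on the smooth locus of $H^\circ$, and that $Z$ meets $H^\circ\cap\Sing H$ in dimension at most five. The remaining part of $Z$ is $Z\cap V(u)=V(u,q_9(v'))$, which has dimension at most five by \eqref{five}.

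Thus $Z$ has dimension nine and $\dim\Sing Z\le5$. As it is locally defined by four equations, it is a local complete intersection. It is normal by Serre's criterion, and it is irreducible because any two components meet. A local complete intersection that is regular in codimension three is locally factorial \cite[XI, Corollaire~3.14]{SGA2}. Finally, (2) is Proposition~\ref{notstci}.
\end{proof}

\begin{Remark}
The ninefold of Theorem~\ref{regular} is nowhere smooth over $L$, since $d\psi$ has rank at most one. That of Theorem~\ref{factorial} is singular along $Z\cap V(u)$, where the differentials of its equations lie in the span of $dt$ and $d(q_9(v''))$. The transformations that would remove these singularities add multiples of $v$ to $u$, and their coefficients would have negative degree. In Theorem~\ref{thm} there is no grading, so they are available.
\end{Remark}

\section{Strange varieties}\label{strange}

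\subsection{Outline}
In this section $K$ is algebraically closed of any characteristic. A smooth variety $X\subset\PP^N$ is called strange if its embedded tangent spaces have a common point.

In characteristic two, $Q^{13}$ contains smooth ninefolds, for instance hyperplane sections of $\bS$. One could hope to find one that is the full preimage of a subvariety of $\PP^{13}$ under the projection from the nucleus in Example~\ref{r2}. That subvariety would be smooth, and its preimage would be strange. The next theorem rules this out.

Lluis and Samuel proved that the only smooth strange curves are lines, and conics in characteristic two; see \cite[Theorem~IV.3.9]{HAG}. Kleiman and Piene proved that a smooth non-linear strange hypersurface is an odd-dimensional quadric in characteristic two \cite[Theorem~7]{KP}. Furukawa extended this to complete intersections \cite{Fu}; see also \cite[Remark~6.3]{FS}. He moves a complete intersection with an isolated singular point in a parameter space. We move a one-form with an isolated zero instead, which requires no hypothesis on the equations.

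\begin{Theorem}\label{thmstrange}
Let $X\subset\PP^N$ be a smooth irreducible projective variety of dimension $n\ge1$ which is strange and is not a linear subspace. Then $K$ has characteristic two, $n$ is odd, and $X$ is a quadric in a linear subspace $\PP^{n+1}$.
\end{Theorem}

\subsection{One-forms without zeros}

\begin{Lemma}\label{zeros}
Let $\cE$ be a vector bundle of rank $n$ on a smooth projective variety $Y$ of dimension~$n$. If $\cE$ has a section $\omega$ without zeros, then no section $\theta$ of $\cE$ has an isolated zero.
\end{Lemma}

\begin{proof}
Suppose that $y$ is an isolated zero of $\theta$, and consider the zero locus of $\lambda\theta+\mu\omega$ in $Y\times\PP^1$. A component through $(y,(1:0))$ has dimension at least one, and it is not contained in the fiber over $(1:0)$. So it maps onto $\PP^1$, and its points over $(0:1)$ are zeros of $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmstrange}]
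Choose coordinates $(s:x_0:\dots:x_{N-1})$ in which the common point is $o=(1:0:\dots:0)$. The blow-up of $\PP^N$ in $o$ is the $\PP^1$-bundle $B_1=\PP(\cO\oplus\cO(1))$ over $\PP^{N-1}$. Let $X'\subset B_1$ be the strict transform of $X$, which is smooth, and let $\overline X$ be its image in $\PP^{N-1}$.

If $\dim\overline X<n$, then $X$ is a smooth cone with vertex $o$, hence linear. So $X'\to\overline X$ is generically finite. We may assume that $x_0\neq0$ on $\overline X$, and then $K(X)$ is generated over $K(\overline X)$ by $s/x_0$. The extension is inseparable, since $o$ lies on all tangent spaces. Hence the characteristic is a prime $p$. Let $r>1$ be the inseparable degree.

\emph{Step 1: a one-form without zeros.} Raising the fiber coordinate to the $r$-th power gives a finite flat morphism of degree $r$,
\[
\varphi\colon\ B_1\longrightarrow B_r:=\PP(\cO\oplus\cO(r)).
\]
Let $Y:=\varphi(X')$, with its reduced structure. Its function field is $K(\overline X)((s/x_0)^r)$. So $Y\to\overline X$ is separable and $X'\to Y$ has degree $r$.

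The scheme $\varphi^{-1}(Y)$ is flat of degree $r$ over $Y$ and contains $X'$. The ideal of $X'$ in it is a torsion submodule of a locally free $\cO_Y$-module, hence zero. Thus $X'=\varphi^{-1}(Y)$. Since $X'$ is smooth and faithfully flat over $Y$, the variety $Y$ is smooth.

Over $x_i\neq0$ let $\tau_i:=(s/x_i)^r$. Near any point of $Y$, one of the functions $\tau=\tau_i^{\pm1}$ is regular, and $X'$ is the hypersurface $\sigma^r=\tau$ in $Y\times\Af^1$. As $X'$ is smooth, $d\tau$ does not vanish at that point.

We have $d\tau_i=(x_j/x_i)^rd\tau_j$, so the $x_i^r\,d\tau_i$ glue to a rational section $\omega$ of $\Omega_Y\otimes\cO_Y(r)$. Here $\cO_Y(1)$ is pulled back from $\PP^{N-1}$. Let $E$ be the divisor $1/\tau_i=0$ on $Y$; it is empty if $o\notin X$. Since $d\tau_i=-\tau_i^2\,d(1/\tau_i)$, the form $\omega$ is a regular section without zeros of
\[
\cE:=\Omega_Y\otimes\cO_Y(r)\otimes\cO_Y(2E).
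\]

Choose $y\in Y\setminus E$ at which $Y\to\overline X$ is \'etale, and let $\bar y\in\overline X$ be its image, a smooth point. Sections of $\Omega_{\PP^{N-1}}(r)$ pull back to sections of $\cE$. By Lemma~\ref{zeros}, \emph{no section of $\Omega_{\PP^{N-1}}(r)$ restricts to a one-form on $\overline X$ with an isolated zero at $\bar y$.}

\emph{Step 2: one-forms with an isolated zero.} Choose the $x_i$ so that $\bar y=(1:0:\dots:0)$ and so that, on the chart $x_0=1$, the functions $x_1,\dots,x_n$ are local parameters on $\overline X$ at $\bar y$. The forms $x_i\,dx_j-x_j\,dx_i$ are sections of $\Omega_{\PP^{N-1}}(2)$, and on our chart they include the $dx_j$.

If $r\ge3$, then $\sum_{i=1}^nx_i\,dx_i$ comes from $\Omega_{\PP^{N-1}}(r)$, and it has an isolated zero at $\bar y$. Hence $r=p=2$. Now let
\[
\theta_0:=\sum_{1\le i\le n/2}(x_{2i-1}\,dx_{2i}+x_{2i}\,dx_{2i-1}).
\]
For even $n$ this form has an isolated zero at $\bar y$. Hence $n$ is odd.

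Suppose that $\overline X$ is not linear. Then some line $l$ tangent to $\overline X$ at $\bar y$ is not contained in $\overline X$, and we may assume that $x_1,\dots,x_{n-1}$ vanish on $l$. These functions define a smooth germ of a curve $\Gamma\subset\overline X$ with tangent line $l$. In particular $\Gamma$ is not a line.

The restrictions of the $x_i\,dx_j-x_j\,dx_i$ to $\Gamma$ are the Pl\"ucker coordinates of its tangent lines. They therefore span a space of dimension at least two. So some linear combination $\eta$ of these forms has a restriction to $\Gamma$ which vanishes at $\bar y$ but is not identically zero. Write $\eta=\sum_{j=1}^n\eta_j\,dx_j$ on $\overline X$. After subtracting constant multiples of $dx_1,\dots,dx_{n-1}$, all $\eta_j$ vanish at $\bar y$, while $\eta_n|_\Gamma\ne0$.

For $c\in K^*$, the zeros of $\theta_0+c\eta$ near $\bar y$ are the solutions of
\[
x_{2i}+c\,\eta_{2i-1}=0,\qquad x_{2i-1}+c\,\eta_{2i}=0\quad(2i<n),\qquad\eta_n=0 .
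\]
The point $\bar y$ solves this system for every $c\in K$, and it is an isolated solution for $c=0$. By semicontinuity of the local fiber dimension it is isolated for general $c$. This contradicts Step~1.

Hence $\overline X$ is a linear space of dimension $n$, and $X$ is a hypersurface in the cone over it, which is a $\PP^{n+1}$. By the theorem of Kleiman and Piene quoted above, $X$ is a quadric.
\end{proof}

\subsection{Wahl's theorem}
In characteristic zero, Wahl \cite{W} proved that a smooth projective variety $X$ of dimension $n\geq2$, with an ample line bundle $L$ such that $H^0(T_X\otimes L^{-1})\ne0$, is $\PP^n$. He also noticed that odd-dimensional quadrics are exceptions in characteristic two. For very ample $L$ there are no others.

\begin{Corollary}
Let $X\subset\PP^N$ be a smooth irreducible projective variety of dimension at least two, with $H^0(T_X(-1))\ne0$. Then $X$ is a linear subspace or an odd-dimensional quadric in characteristic two.
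\end{Corollary}

\begin{proof}
Let $\sigma$ be a non-zero section of $T_X(-1)$. The fiber of $T_{\PP^N}(-1)$ at $y$ is $K^{N+1}/\langle y\rangle$; let $w_y\in K^{N+1}$ represent $\sigma(y)$. If $\sigma(y)\ne0$, then $y$ and $w_y$ span a tangent line $l_y$ of $X$.

For a linear form $x$, the rule $y\mapsto x(w_y)$ defines a regular function on $X\cap\{x=0\}$. This hyperplane section is connected, so the function is constant on its points. Thus $x(w_y-w_{y'})=0$ for every $x$ that vanishes at $y$ and $y'$. In other words, $w_y-w_{y'}$ lies in the span of $y$ and $y'$. Hence any two of the lines $l_y$ meet.

Lines that meet pairwise either lie in a plane or pass through a common point. In the first case $X$ is that plane. In the second case $X$ is strange, and Theorem~\ref{thmstrange} applies.
\end{proof}

\end{document}
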